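\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A local-global principle for linear cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37D20; Secondary 37A20, 37H15}


\begin{abstract}
We prove that the traces along periodic orbits determine a fiber bunched cocycle over a hyperbolic system up to semisimplification and H\"older cohomology. For irreducible cocycles, and for typical ones, conjugacy of the periodic data therefore implies H\"older cohomology, with no condition on the conjugating matrices. Over expanding maps, the classification holds for all H\"older cocycles.
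\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f:X\to X$ be a hyperbolic system, for instance a transitive Anosov diffeomorphism or a transitive subshift of finite type, and let $\K$ be $\R$ or $\C$. A H\"older map $A:X\to\GL_d(\K)$ generates the linear cocycle
$$A^n(x)=A(f^{n-1}x)\cdots A(fx)A(x).$$
Two cocycles $A$ and $B$ are said to be H\"older cohomologous if
$$B(x)=C(fx)A(x)C(x)^{-1}$$
for a H\"older map $C:X\to\GL_d(\K)$. Unless an exponent is specified, H\"older means H\"older with some positive exponent. The same definitions apply to cocycles on vector bundles.

There is a corresponding notion at each periodic orbit. We say that $A$ and $B$ have conjugate periodic data if, whenever $f^nq=q$, there is a matrix $C(q)$ with $B^n(q)=C(q)A^n(q)C(q)^{-1}$. A weaker condition is that they have the same periodic traces:
\begin{equation}\label{traces}
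\tr A^n(q)=\tr B^n(q)\qquad\text{for all } n\geq1 \text{ and all } q \text{ with } f^nq=q.
\end{equation}
Cohomologous cocycles have conjugate periodic data. The non-abelian Liv\v{s}ic problem is to go back from these local conjugacies, one for each orbit, to a global one. The difficulty is that the matrices $C(q)$ are not unique, and that nothing is assumed to relate them at different orbits. Since traces do not see extensions, we separate the problem into two questions.

\vspace{3mm}

{\bf Question 1:} Suppose that $A$ and $B$ have the same periodic traces. Can they be put in block triangular form so that their diagonal blocks are H\"older cohomologous, up to order?

\vspace{3mm}

{\bf Question 2:} For which $A$ is every cocycle with periodic data conjugate to those of $A$ H\"older cohomologous to $A$? Is this so for most $A$?

\vspace{3mm}

For $d=1$ both questions are answered by the theorem of Liv\v{s}ic \cite{livsic}, and Kalinin \cite{kalinin} proved that the trivial cocycle has the property in Question 2 for every $d$. Much of the work on a general pair of cocycles has been done under the assumption of fiber bunching. If $\nu<1$ is the hyperbolicity constant of $f$ (see Section 2), a $\beta$-H\"older cocycle $A$ is {\it fiber bunched} if there are $c>0$ and $\theta<1$ such that
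\begin{equation}\label{bunching}
\|A^n(x)\|\,\|A^n(x)^{-1}\|\,\nu^{n\beta}\leq c\,\theta^n\qquad\text{for all } x\in X,\ n\geq 0.
\end{equation}
Backes \cite{backes} and Sadovskaya \cite{sad2} proved that fiber bunched cocycles with {\it equal} periodic data are cohomologous. Sadovskaya also treated conjugate periodic data when $q\mapsto C(q)$ is H\"older continuous at a fixed point.

Without a hypothesis on $C(q)$, the known results concern special classes of cocycles. Parry \cite{parry} and Schmidt \cite{schmidt} considered compact groups, assuming that the skew product is transitive. Ceki\'c and Lefeuvre \cite{cekic} proved that unitary cocycles over transitive Anosov flows are determined by their periodic traces. In dimension two there are the results of Sadovskaya \cite{sad1}, which include cocycles that have conjugate periodic data and are not cohomologous, and a result of Marshall Reber and Pavez-Molina \cite{reber} on fiber bunched cocycles with an elliptic return matrix. The recent papers of Kalinin and Sadovskaya \cite{ks} and of Wang \cite{wang} deal with periodic data which are constant or nearly constant.

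We answer Question 1 for all fiber bunched cocycles, in every dimension. Call a cocycle {\it irreducible} if it has no invariant H\"older subbundle other than zero and the whole bundle. Say that $A$ and $B$ are {\it cohomologous up to semisimplification} if they have invariant flags of H\"older subbundles
$$0=E_0\subset E_1\subset\cdots\subset E_s,\qquad 0=E'_0\subset E'_1\subset\cdots\subset E'_s,$$
ending with the whole bundles, such that the cocycles induced on the $E_i/E_{i-1}$ are H\"older cohomologous, in some order, to those induced on the $E'_i/E'_{i-1}$.

\begin{theorem}\label{1}
Let $A,B:X\to\GL_d(\K)$ be $\beta$-H\"older cocycles over a hyperbolic system, with $A$ fiber bunched. Then $A$ and $B$ have the same periodic traces if and only if they are cohomologous up to semisimplification. If $A$ is irreducible, this happens if and only if $A$ and $B$ are H\"older cohomologous.
\end{theorem}

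In the non-invertible case no bunching is needed.

\begin{theorem}\label{2}
Let $f$ be an expanding map of a closed connected manifold, or a transitive one-sided subshift of finite type. Two H\"older cocycles over $f$ have the same periodic traces if and only if they are cohomologous up to semisimplification. If one of them is irreducible, or if both are direct sums of irreducible cocycles, this happens if and only if they are H\"older cohomologous.
\end{theorem}

Irreducibility is not a dense condition, since dominated splittings persist under perturbation. To answer the second part of Question 2 we use the typical cocycles of Bonatti and Viana, whose definition is recalled in Section 6. Over a mixing subshift of finite type, they form an open and dense set of real fiber bunched cocycles \cite{bv,park}.

\begin{theorem}\label{3}
Let $A$ be a typical fiber bunched $\beta$-H\"older cocycle over a hyperbolic system. Every $\beta$-H\"older cocycle with the same periodic traces as $A$ is H\"older cohomologous to $A$.
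\end{theorem}

The bunching hypothesis cannot be removed from Theorem \ref{1}. In Section 7 we construct two Lipschitz $\SL_2(\R)$-cocycles over the full shift which have conjugate periodic data, preserve no continuous line field, and are not continuously cohomologous.

Theorems \ref{1} and \ref{2} are analogues of the Brauer--Nesbitt theorem. For unitary cocycles one can reduce to that theorem: homoclinic orbits define a representation of a free monoid, and its character is a limit of periodic traces \cite{parry,cekic}. This uses the fact that suitable powers of a unitary matrix tend to the identity. For a general cocycle, the leading term of the trace along a long periodic orbit sees only the largest eigenvalues of a return matrix, and what one recovers is a single matrix coefficient. We show that this is enough. Cocycles with stable holonomy form an abelian category, in which one common non-zero matrix coefficient forces a common constituent. We then remove that constituent and repeat the argument.

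\section{Hyperbolic systems and holonomies}

Let $f$ be a bi-Lipschitz homeomorphism of a compact metric space $X$. For a fixed $\epsilon>0$, put
$$W^s_\epsilon(x)=\{y : \dist(f^nx,f^ny)\leq\epsilon \text{ for all } n\geq0\},\qquad W^s(x)=\bigcup_{n\geq0}f^{-n}W^s_\epsilon(f^nx),$$
and define $W^u_\epsilon(x)$ and $W^u(x)$ in the same way using $f^{-1}$. We call $f$ a {\it hyperbolic system} if there are $\epsilon,\delta,c>0$ and $0<\nu<1$ with the following properties.

\begin{enumerate}
\item[(a)] If $y\in W^s_\epsilon(x)$, then $\dist(f^nx,f^ny)\leq c\,\nu^n\dist(x,y)$ for $n\geq0$. The same holds for $W^u_\epsilon$ and $f^{-1}$.
\item[(b)] If $\dist(x,y)<\delta$, then $W^s_\epsilon(x)\cap W^u_\epsilon(y)$ consists of a single point $[x,y]$, which is a H\"older function of $(x,y)$.
\item[(c)] If $\dist(x,f^Nx)<\delta$, there is a point $q=f^Nq$ with
$$\dist(f^ix,f^iq)\leq c\,\dist(x,f^Nx)\,\nu^{\min(i,N-i)}\qquad(0\leq i\leq N).$$
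\item[(d)] For every $x$, the sets $\bigcup_{n\geq0}W^s(f^{-n}x)$ and $\bigcup_{n\geq0}W^u(f^nx)$ are dense.
\end{enumerate}

These are standard properties of transitive Anosov diffeomorphisms, of basic sets, of transitive subshifts of finite type, and of the natural extensions of the maps in Theorem \ref{2}; cf.\ \cite{kh}. By (c) and compactness, periodic points exist.

By a H\"older bundle $E$ we mean a H\"older family of subspaces $E_x$, of constant dimension, of some $\K^D$. Quotient bundles are identified with orthogonal complements. A linear map defined on $E_x$ is regarded as a matrix by extending it by zero on $E_x^\perp$. This does not affect compositions or traces, and it allows us to compare maps defined on different fibers. A cocycle on $E$ is a H\"older family of isomorphisms $A(x):E_x\to E_{fx}$.

A {\it stable holonomy} for a cocycle is a family of isomorphisms $H_{x,y}:E_x\to E_y$, for $y\in W^s(x)$, such that
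$$H_{x,x}=1,\qquad H_{y,z}H_{x,y}=H_{x,z},\qquad A(y)H_{x,y}=H_{fx,fy}A(x),$$
and such that $H_{x,y}$ is a H\"older function on the set of pairs with $y\in W^s_\epsilon(x)$.

The following elementary lemma will be used several times.

\begin{lem}\label{interpolation}
Let $\phi_a$, $a\geq 1$, be matrix valued functions on a bounded metric space which converge to $\phi$. Suppose that $\|\phi-\phi_a\|_\infty\leq c\,\theta^a$, and that $\phi_a$ is $\beta$-H\"older with constant $cL^a$, where $\theta<1<L$. Then $\phi$ is H\"older.
\end{lem}

\begin{proof}
We have $\|\phi(x)-\phi(y)\|\leq2c\,\theta^a+cL^a\dist(x,y)^\beta$. Choose $a$ so that $(\theta/L)^a$ is comparable to $\dist(x,y)^\beta$.
\end{proof}

We need one result from the literature. It is Theorem 1.3 of \cite{kalinin}; the remarks after Theorem 1.4 there record that it holds for bundles, and under the closing property (c). A complex cocycle may be regarded as a real one.

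\begin{theorem}[Kalinin]\label{kalinin}
Let $A$ be a H\"older cocycle over a hyperbolic system. Suppose that, whenever $f^nq=q$, the eigenvalues of $A^n(q)$ on $E_q$ have modulus between $\rho_1^n$ and $\rho_2^n$. Then for every $\eta>0$ there is $c_\eta$ such that
$$\|A^n(x)\|\leq c_\eta(\rho_2e^\eta)^n,\qquad\|A^n(x)^{-1}\|\leq c_\eta(\rho_1^{-1}e^\eta)^n$$
for all $x\in X$ and $n\geq0$.
\end{theorem}

The next lemma is essentially known, cf.\ \cite{bgv,sad2}. It is the only place where bunching enters the proof of Theorem \ref{1}.

\begin{lem}\label{holonomy}
Let $A,B:X\to\GL_d(\K)$ be $\beta$-H\"older cocycles with the same periodic traces, and let $A$ be fiber bunched. Then $B$ is fiber bunched, and both cocycles have stable holonomies.
\end{lem}

\begin{proof}
Let $f^nq=q$. Applying (\ref{traces}) to all multiples of $n$, we see that $A^n(q)$ and $B^n(q)$ have the same eigenvalues. Applying (\ref{bunching}) to all multiples of $n$, we see that the ratio of any two of these has modulus at most $(\theta\nu^{-\beta})^n$. The ratios are the periodic eigenvalues of $B\otimes{}^tB^{-1}$, whose $n$-th iterate has norm $\|B^n(x)\|\,\|B^n(x)^{-1}\|$. Hence $B$ is fiber bunched by Theorem \ref{kalinin}.

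Choose $N$ with $\|A^N(x)\|\,\|A^N(x)^{-1}\|\,\nu^{N\beta}<1/4$ for all $x$. By uniform continuity, $\|A^N(x)\|\,\|A^N(y)^{-1}\|\,\nu^{N\beta}<1/2$ when $x$ and $y$ are close enough. Therefore $\|A^n(x)\|\,\|A^n(y)^{-1}\|\,\nu^{n\beta}$ decays exponentially, uniformly for $y\in W^s_\epsilon(x)$. Consecutive terms of the sequence $A^n(y)^{-1}A^n(x)$ differ by
$$A^n(y)^{-1}\big(A(f^ny)^{-1}A(f^nx)-1\big)A^n(x),$$
and the middle factor is $O(\nu^{n\beta})$. So the limit
$$H_{x,y}=\lim_{n\to\infty}A^n(y)^{-1}A^n(x)$$
exists for $y\in W^s_\epsilon(x)$, and hence for $y\in W^s(x)$. It satisfies the three identities, and it is H\"older by Lemma \ref{interpolation}. The same applies to $B$.
\end{proof}

\section{Cocycles with holonomy as an abelian category}

Fix a hyperbolic system. Let $\cH$ be the category whose objects are H\"older bundles equipped with a cocycle and a stable holonomy, and whose morphisms are the H\"older bundle maps commuting with both. No bunching is assumed, and unstable holonomies play no role.

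The following lemma produces subobjects. Similar uses of the semicontinuity of an invariant dimension can be found in \cite{bochi,grh}.

\begin{lem}\label{rank}
Let $(V,A,H)$ be an object of $\cH$, and let $S_x\subset V_x$, $x\in X$, be subspaces such that:
\begin{enumerate}
\item[(i)] $A(x)S_x\subset S_{fx}$, and $H_{x,y}S_x=S_y$ for $y\in W^s(x)$;
\item[(ii)] every vector in $S_x$ is the value at $x$ of a H\"older section $s$ of $V$, defined near $x$, with $s(w)\in S_w$ for all $w$.
\end{enumerate}
Then $S$ is a subobject of $V$.
\end{lem}

\begin{proof}
By (ii), $\dim S_x$ is lower semicontinuous, so the set $U$ on which it attains its maximum is open. Let $x\in X$. By (d), there are $u\in U$ and $n\geq0$ with $f^nu\in W^s(x)$. Then $\dim S_x\geq\dim S_u$ by (i). Thus the dimension is constant. Now (ii) gives local H\"older frames for $S$, so $S$ is a H\"older subbundle, and the inclusions in (i) are equalities.
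\end{proof}

\begin{cor}\label{abelian}
The category $\cH$ is abelian, with kernels and cokernels computed fiberwise, and all its objects have finite length.
\end{cor}

\begin{proof}
The fiberwise image of a morphism satisfies (i) and (ii), so every morphism has constant rank. Its kernel, image and cokernel are therefore H\"older bundles, and they inherit the cocycle and the holonomy. A fiberwise bijective morphism has a H\"older inverse. The length of an object is at most its rank.
\end{proof}

By the Jordan--H\"older theorem, each object $E$ has well-defined simple constituents, counted with multiplicity. We write $E^{ss}$ for their direct sum. Traces are additive in exact sequences, so $E$ and $E^{ss}$ have the same periodic traces.

\section{Periodic traces versus homoclinic traces}

In this section we extract a matrix coefficient from the periodic traces. The method of closing up long homoclinic orbits goes back to \cite{parry,schmidt}. The asymptotic formula we obtain is a cocycle version of a familiar one for powers of a proximal matrix, as used in \cite{bcls}; we do not assume proximality. The letter $\theta$ denotes a constant in $(0,1)$ which may increase from line to line.

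Fix a point $p$ with $f^kp=p$. Let $(E,A,H)$ be a non-zero object of $\cH$, and let $r>0$ be the spectral radius of $P=A^k(p)$. Let $\Pi$ be the spectral projection of $P$ corresponding to all the eigenvalues of modulus $r$. It is defined over $\K$, and its image $E^+$ is a non-zero subspace of $E_p$.

Given $\eta>0$, there is an operator norm in which $\|P\|<re^\eta$, and hence $\|A^k(x)\|<re^\eta$ for $x$ in a neighbourhood $U_\eta$ of $p$. Consequently,
\begin{equation}\label{growth}
\|A^k(x_1)\cdots A^k(x_a)\|=O\big((re^\eta)^a\big)
\end{equation}
provided that the number of $x_i$ outside $U_\eta$ is bounded independently of $a$.

\begin{lem}\label{sigma}
There are linear maps $\Sigma(y):E^+\to E_y$, for $y\in W^u(p)$, such that
\begin{equation}\label{past}
A^{ka}(f^{-ka}y)=\Sigma(y)P^a\Pi+O\big((r\theta)^a\big)\qquad\text{as } a\to\infty.
\end{equation}
The map $\Sigma$ is H\"older on $W^u_\epsilon(y)$ for every $y\in W^u(p)$, and $\Sigma(p)$ is the inclusion of $E^+$ in $E_p$. Further, for $z\in W^s(p)$,
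\begin{equation}\label{future}
A^{ka}(z)=P^a\,\Pi H_{z,p}+O\big((r\theta)^a\big).
\end{equation}
\end{lem}

\begin{proof}
Put $F_a=A^{ka}(f^{-ka}y)$. The points $f^{-ka}y$ tend to $p$ exponentially fast, and $A^k$ is H\"older. Using (\ref{growth}) with $\eta$ small, we get
$$F_{a+1}=F_aA^k(f^{-k(a+1)}y)=F_aP+R_a,\qquad R_a=O\big((r\theta)^a\big).$$
Let $Q$ be the inverse of $P$ on $E^+$, extended by zero on the kernel of $\Pi$. For $a\geq1$,
$$F_{a+1}Q^{a+1}-F_aQ^a=R_aQ^{a+1}.$$
Both $r^a\|Q^a\|$ and $r^{-a}\|P^a\|$ grow at most polynomially. Hence $F_aQ^a$ converges with error $O(\theta^a)$. The limit has image in $E_y$ and vanishes on the kernel of $\Pi$, so we may write it as $\Sigma(y)\Pi$. Multiplying by $P^a$ gives
$$F_a\Pi=\Sigma(y)P^a\Pi+O\big((r\theta)^a\big).$$
On the other hand,
$$F_{a+1}(1-\Pi)=F_a(1-\Pi)\cdot P(1-\Pi)+R_a(1-\Pi),$$
and $P(1-\Pi)$ has spectral radius less than $r$. Iterating this relation, we find that $F_a(1-\Pi)=O((r\theta)^a)$. This proves (\ref{past}).

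The estimates are uniform on each local unstable set contained in $W^u(p)$, and the H\"older constant of $F_aQ^a$ grows at most exponentially with $a$. So $\Sigma$ is H\"older on such a set by Lemma \ref{interpolation}. For $y=p$ we have $F_aQ^a=\Pi$.

Finally, $A^{ka}(z)=H_{p,f^{ka}z}P^aH_{z,p}$. Here $H_{p,f^{ka}z}=H_{p,p}+O(\theta^a)$ and $P^a=P^a\Pi+O((r\theta)^a)$, which gives (\ref{future}).
\end{proof}

For $y\in W^u(p)$ and $n\geq0$ such that $f^ny\in W^s(p)$, define an endomorphism of $E^+$ by
$$M_E(y,n)=\Pi\,H_{f^ny,p}\,A^n(y)\,\Sigma(y).$$

\begin{prop}\label{coefficient}
If two non-zero objects $E$ and $E'$ of $\cH$ have the same periodic traces, then $\tr M_E(y,n)=\tr M_{E'}(y,n)$ for all such $y$ and $n$.
\end{prop}

\begin{proof}
We use primes for the data attached to $E'$. All positive powers of $P$ and $P'$ have the same traces, so $r=r'$. Write $M=M_E(y,n)$ and $z=f^ny$. For large $a$, put
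$$y_a=f^{-ka}y,\qquad N=n+2ka.$$
Both $y_a$ and $f^Ny_a=f^{ka}z$ are within $O(\nu^{ka})$ of $p$. By (c), there is a point $q_a=f^Nq_a$ such that $\dist(f^iq_a,f^iy_a)=O(\nu^{ka})$, uniformly for $0\leq i\leq N$.

Write each of $A^N(y_a)$ and $A^N(q_a)$ as a product of $a$ blocks of length $k$, one block of length $n$, and $a$ further blocks of length $k$. Corresponding blocks differ by $O(\nu^{ka\beta})$, where $\beta$ is a H\"older exponent of $A$. For fixed $\eta$, all but a bounded number of the blocks in either product start in $U_\eta$. Replacing the blocks one at a time and using (\ref{growth}), we obtain
$$A^N(q_a)-A^N(y_a)=O\big(a\,(re^\eta)^{2a}\nu^{ka\beta}\big),$$
which is $O((r^2\theta)^a)$ if $\eta$ is small. Now $A^N(y_a)=A^{ka}(z)A^n(y)A^{ka}(f^{-ka}y)$. By Lemma \ref{sigma},
$$\tr A^N(q_a)=\tr(P^{2a}M)+O\big((r^2\theta)^a\big),$$
the trace on the right being taken on $E^+$.

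The points $q_a$ do not depend on the cocycle. Therefore the sequence
$$t_a=\tr(P^{2a}M)-\tr(P'^{\,2a}M'),\qquad a\geq0,$$
is $O((r^2\theta)^a)$. The eigenvalues of $P$ on $E^+$ and of $P'$ on $E'^+$ all have modulus $r$. So $\sum_{a\geq0}t_aZ^a$ is a rational function which vanishes at infinity, and whose poles lie on the circle $|Z|=r^{-2}$. But the series converges in a larger disc. The function thus has no poles, and is zero. In particular $t_0=0$.
\end{proof}

\section{Local-global principle up to semisimplification}

We now prove the following theorem, and deduce Theorems \ref{1} and \ref{2} from it.

\begin{theorem}\label{main}
Two objects $E$ and $E'$ of $\cH$ have the same periodic traces if and only if $E^{ss}\cong E'^{ss}$.
\end{theorem}

The main step is to find one common constituent.

\begin{prop}\label{common}
Two non-zero objects $E$ and $E'$ of $\cH$ with the same periodic traces have a simple constituent in common.
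\end{prop}

\begin{proof}
Keep the notation of Section 4. Define bundles $Y$ and $Y'$ by
$$Y_x=\Hom(E^+,E_x),\qquad Y'_x=\Hom(E'^+,E'_x),$$
and let the cocycles and holonomies act by composition on the left. As objects of $\cH$, these are direct sums of copies of $E$ and of $E'$ respectively. It suffices to show that they have a non-zero subquotient in common.

Let $V=Y\oplus Y'$, and write $\mathbf A$ and $\mathbf H$ for its cocycle and holonomy. Lemma \ref{sigma} gives a section $\sigma=(\Sigma,\Sigma')$ of $V$ over $W^u(p)$. For $x\in X$, let $S_x\subset V_x$ be the span of the vectors
\begin{equation}\label{generators}
\mathbf H_{f^ny,x}\,\mathbf A^n(y)\,\sigma(y),\qquad y\in W^u(p),\quad n\geq0,\quad f^ny\in W^s(x).
\end{equation}

We claim that $S$ is a subobject of $V$. Condition (i) of Lemma \ref{rank} follows from the identities satisfied by the holonomy. It is enough to check (ii) for a vector of the form (\ref{generators}). Choose $m\geq0$ such that $f^{n+m}y$ lies in $W^s_\epsilon(f^mx)$ and is at distance less than $\delta$ from $f^mx$. For $w$ near $x$, put
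$$y(w)=f^{-n-m}[f^mw,f^{n+m}y].$$
This is a H\"older function of $w$, with values in $W^u_\epsilon(y)\subset W^u(p)$. We have $y(x)=y$ and $f^{n+m}y(w)\in W^s_\epsilon(f^mw)$. The section
$$w\longmapsto\mathbf H_{f^ny(w),w}\,\mathbf A^n(y(w))\,\sigma(y(w))$$
takes its values in $S$, and has the required value at $x$. It is equal to
$$\mathbf A^m(w)^{-1}\,\mathbf H_{f^{n+m}y(w),f^mw}\,\mathbf A^{n+m}(y(w))\,\sigma(y(w)),$$
in which every factor is H\"older. This proves the claim.

Consider the linear form on $V_p$ given by
$$\lambda(\phi,\phi')=\tr(\Pi\phi)-\tr(\Pi'\phi').$$
For $x=p$, its value on the vector (\ref{generators}) is $\tr M_E(y,n)-\tr M_{E'}(y,n)$. By Proposition \ref{coefficient}, $\lambda$ vanishes on $S_p$. Taking $y=p$ and $n=0$, we see that $S_p$ contains $(\Sigma(p),\Sigma'(p))$. It does not contain $(\Sigma(p),0)$, because
$$\lambda(\Sigma(p),0)=\dim E^+\neq0.$$
Hence the object
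$$G=S\big/\big((S\cap Y)\oplus(S\cap Y')\big)$$
is non-zero. As in Goursat's lemma, the first projection embeds $G$ in $Y/(S\cap Y)$, and the second embeds it in $Y'/(S\cap Y')$. All these constructions take place in $\cH$, by Corollary \ref{abelian}. So $G$ is a subquotient of both $Y$ and $Y'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $E^{ss}\cong E'^{ss}$, the periodic traces agree. Conversely, suppose that they agree, and write
$$E^{ss}\cong G\oplus F,\qquad E'^{ss}\cong G\oplus F',$$
where $F$ and $F'$ have no constituent in common. Then $F$ and $F'$ have the same periodic traces. Their return maps at $p$ are invertible and all their positive powers have the same traces, so $F$ and $F'$ have the same rank. By Proposition \ref{common}, this rank is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{1}]
Cocycles which are cohomologous up to semisimplification have the same periodic traces. For the converse, Lemma \ref{holonomy} makes $A$ and $B$ into objects $E$ and $E'$ of $\cH$. By Theorem \ref{main}, composition series of $E$ and $E'$ are flags of the required kind. If $A$ is irreducible, then $E$ is simple. In that case $E'$ has $E$ as its only constituent, with multiplicity one, and so $E'\cong E$.
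\end{proof}

\begin{proof}[Proof of Theorem \ref{2}]
Let $\widehat X$ be the natural extension of $f$. It is the space of sequences $\hat x=(x_0,x_{-1},\dots)$ with $fx_{-n-1}=x_{-n}$, with the metric $\sum_{n\geq0}2^{-n}\dist(x_{-n},y_{-n})$. Two points lie in the same stable set exactly when $f^nx_0=f^ny_0$ for some $n\geq0$. If they lie in the same local stable set, then $x_0=y_0$. Hence the pullback to $\widehat X$ of any H\"older cocycle $A$ on $X$ has the stable holonomy
$$H_{\hat x,\hat y}=A^n(y_0)^{-1}A^n(x_0),$$
which is the identity along the fibers of $\widehat X\to X$.

It follows that subobjects of such pullbacks, and morphisms between their subquotients, are constant along these fibers. They therefore descend to $X$. They are H\"older on $X$, since two nearby points of $X$ have lifts at a comparable distance, obtained by following the same inverse branches. Conversely, every invariant H\"older subbundle on $X$ pulls back to a subobject. Thus $A$ is irreducible exactly when its pullback is simple, and all the assertions follow from Theorem \ref{main}.
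\end{proof}

\noindent{\bf Remark:} In the last assertion of Theorem \ref{1}, it is enough that $A$ have no proper non-zero H\"older subbundle which is invariant under both the cocycle and its stable holonomy. We make no claim that the exponent of the resulting conjugacy is $\beta$.

\section{Local-global principle for typical cocycles}

This section is devoted to Theorem \ref{3}. Let $A:X\to\GL_d(\K)$ be fiber bunched, with the stable holonomy $H$ of Lemma \ref{holonomy}, and let $E$ be the resulting object of $\cH$. The same construction for $f^{-1}$ gives an unstable holonomy $H^u_{x,y}$, defined for $y\in W^u(x)$. We use the same symbols for the maps induced on exterior powers.

Following \cite{bv}, in the formulation of \cite{park}, we call $A$ {\it typical} if there are points $p=f^kp$ and $z\in W^s(p)\cap W^u(p)$ such that:
\begin{enumerate}
\item[(i)] the eigenvalues of $P=A^k(p)$ have distinct moduli, and $\wedge^jP$ has simple eigenvalues for $0<j<d$;
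\item[(ii)] in a basis of eigenvectors of $P$, all the minors of $\psi=H_{z,p}H^u_{p,z}$ are non-zero.
\end{enumerate}

A typical cocycle need not be simple in $\cH$. However, its subobjects are separated from their quotients by a uniform gap.

\begin{lem}\label{gap}
Let $A$ be typical, and let $F$ be a proper non-zero subobject of $E$. There is $\kappa<1$ with the following property. If $f^mq=q$, and $\tau$ and $\tau'$ are eigenvalues of $A^m(q)$ on $F_q$ and on $E_q/F_q$ respectively, then $|\tau|\leq\kappa^m|\tau'|$.
\end{lem}

\begin{proof}
Let $j$ be the rank of $F$, and let $L=\wedge^jF$, a line subbundle of $\wedge^jE$. Let $S_x\subset\wedge^jE_x$ be the span of the lines $H^u_{y,x}L_y$, for $y\in W^u(x)$. This family is invariant under the cocycle and under $H^u$. Each vector in one of these lines extends to a local H\"older section with values in $S$: for $w$ near $x$, replace $y$ by $f^n[f^{-n}y,f^{-n}w]$ with $n$ large and fixed, and use a local H\"older section of $L$. By Lemma \ref{rank}, applied to $f^{-1}$, the dimension of $S_x$ is constant.

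The line $L_p$ is an eigenline of $\wedge^jP$. Since $L_z=H_{p,z}L_p$, the space $S_p$ contains $(\wedge^j\psi^{-1})L_p$. The minors of $\psi^{-1}$ are non-zero multiples of minors of $\psi$. So, by (ii), a vector spanning this line has a non-zero component along every eigenline of $\wedge^jP$. As $S_p$ is invariant under $\wedge^jP$, which has simple eigenvalues, we get $S_p=\wedge^jE_p$. Hence $S_x=\wedge^jE_x$ for all $x$.

Let $\alpha$ be a common H\"older exponent for $L$ and $H^u$. Let $f^mq=q$, put $T=\wedge^jA^m(q)$, and let $\mu$ be the eigenvalue of $T$ on $L_q$. Take $y\in W^u(q)$ and $v\in L_y$, and let $v_a\in L_{f^{-am}y}$ be the preimage of $v$ under the cocycle. The logarithm of the norm of the cocycle on $L$ is a H\"older function, and $f^{-am}y$ tends to $q$ exponentially fast. Therefore $\|v_a\|=O(|\mu|^{-a})$. It follows that the vector
$$T^{-a}H^u_{y,q}v=H^u_{f^{-am}y,q}\,v_a$$
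is within $O(|\mu|^{-a}\nu^{am\alpha})$ of $L_q$. The vectors $H^u_{y,q}v$ span $\wedge^jE_q$. Thus every eigenvalue of $T$ on $\wedge^jE_q/L_q$ has modulus at least $|\mu|\nu^{-m\alpha}$. One of these eigenvalues is $\mu\tau'/\tau$, so we may take $\kappa=\nu^\alpha$.
\end{proof}

Call a cocycle $T$ {\it contracting} if $\|T^n(x)\|$ decays exponentially and uniformly in $x$, and {\it expanding} if $\|T^n(x)^{-1}\|$ does. In the next lemma holonomies are ignored.

\begin{lem}\label{split}
Let $G_1,\dots,G_s$ be H\"older bundles with cocycles, such that for $i\neq j$ the cocycle on $\Hom(G_j,G_i)$ is either contracting or expanding. Suppose that a cocycle has an invariant flag of H\"older subbundles whose successive quotients are H\"older cohomologous to $G_1,\dots,G_s$ in some order. Then it is H\"older cohomologous to $G_1\oplus\cdots\oplus G_s$.
\end{lem}

\begin{proof}
By induction on $s$, we may assume that the cocycle has the form
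$$\begin{pmatrix}A_F&b\\0&A_G\end{pmatrix}$$
on $F\oplus G$, where $G$ is one of the $G_j$ and $F$ is the direct sum of the others. Let $T$ be the cocycle on $\Hom(G,F)$, and define a H\"older section $e$ of this bundle by $e(fx)=b(x)A_G(x)^{-1}$. The graph of a section $u$ of $\Hom(G,F)$ is invariant exactly when
$$u(fx)-T(x)u(x)=e(fx).$$
We solve this equation in each summand $\Hom(G,G_i)$, by
$$u(x)=\sum_{n\geq0}T^n(f^{-n}x)\,e(f^{-n}x)\qquad\text{or}\qquad u(x)=-\sum_{n\geq1}T^n(x)^{-1}e(f^nx),$$
according as the summand is contracting or expanding. The solution is H\"older by Lemma \ref{interpolation}, and its graph is an invariant complement to $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{3}]
Let $0=E_0\subset\cdots\subset E_s=E$ be a composition series in $\cH$, and put $G_i=E_i/E_{i-1}$. Let $i<j$, and apply Lemma \ref{gap} to $E_i$. At a point of period $m$, the eigenvalues on $\Hom(G_j,G_i)$ have modulus at most $\kappa^m$, and those on $\Hom(G_i,G_j)$ have modulus at least $\kappa^{-m}$. By Theorem \ref{kalinin}, the first of these cocycles is contracting and the second is expanding.

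Let $B$ be a $\beta$-H\"older cocycle with the same periodic traces as $A$. By Lemma \ref{holonomy} and Theorem \ref{main}, it defines an object of $\cH$ with constituents $G_1,\dots,G_s$. By Lemma \ref{split}, both $A$ and $B$ are H\"older cohomologous to $G_1\oplus\cdots\oplus G_s$.
\end{proof}

\section{Examples}

Let $X=\{0,1\}^\Z$, with $(fx)_n=x_{n+1}$ and $\dist(x,y)=\nu^{\min\{|n|\,:\,x_n\neq y_n\}}$. Let $p$ be the fixed point all of whose coordinates are zero.

We first recall why semisimplification cannot be avoided, even for conjugate periodic data. Examples of this kind are well known, cf.\ \cite{sad1}. Let $a(x)=2$ if $x_0=0$ and $a(x)=1/3$ if $x_0=1$, and put
$$A(x)=\begin{pmatrix}a(x)&0\\0&1\end{pmatrix},\qquad B(x)=\begin{pmatrix}a(x)&x_0\\0&1\end{pmatrix}.$$
These cocycles are Lipschitz, and are fiber bunched if $\nu$ is small. Their periodic data are conjugate, since the eigenvalues $2^i3^{-j}$ and $1$ of a return matrix are distinct. A continuous conjugacy would give a nowhere vanishing continuous invariant section for $B$. Its second coordinate would be constant, and non-zero by inspection at $p$. So there would be a continuous function $u$ with $u(fx)=a(x)u(x)+x_0$. Boundedness forces $u(x)=0$ if $x_n=0$ for all $n\geq0$, and $u(x)=3/2$ if $x_n=1$ for all $n<0$. There is a point satisfying both conditions, so $A$ and $B$ are not cohomologous.

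We next show that Theorem \ref{2} does not extend to invertible systems.

\begin{prop}\label{counter}
Let $\nu=1/2$. There are two Lipschitz cocycles $X\to\SL_2(\R)$ which have conjugate periodic data, have no continuous invariant line field, and are not continuously cohomologous.
\end{prop}

\begin{proof}
We imitate Serre's construction of rank two bundles with a section vanishing at one point. The Lipschitz map
$$s(x)=\Big(\sum_{n\geq0}2^{-n}x_n,\ \sum_{n<0}2^nx_n\Big)\in\R^2$$
vanishes only at $p$. If $x_0=0$, then $s(fx)=\diag(2,1/2)s(x)$. If $x_0=1$, then both $s(x)$ and $s(fx)$ have length at least $1/2$. For $v\neq0$, let $R(v)\in\SL_2(\R)$ be the matrix with columns $v$ and $v^\perp/\|v\|^2$, where $v^\perp$ is $v$ rotated through $\pi/2$. For $t\in\{2,1/2\}$, define
$$A_t(x)=\begin{cases}\diag(2,1/2)&\text{if }x_0=0,\\ R(s(fx))\diag(t,1/t)R(s(x))^{-1}&\text{if }x_0=1.\end{cases}$$
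These cocycles are Lipschitz, and
$$A_t(x)s(x)=t^{x_0}s(fx).$$
They agree at $p$. At any other periodic point, with $j\geq1$ symbols equal to $1$ in a period, both return matrices have the eigenvalues $2^j$ and $2^{-j}$. So the periodic data are conjugate.

Suppose that $L$ is a continuous line field invariant under $A_t$. Then $L_p$ is $\R e_1$ or $\R e_2$. Assume that it is $\R e_1$. If $x\neq p$ and $x_n=0$ for all $n<0$, the lines $\diag(2,1/2)^{-n}L_x$ tend to $\R e_1$, which forces $L_x=\R e_1=\R s(x)$. Hence $L=\R s$ on the dense set $W^u(p)\setminus\{p\}$, and so on $X\setminus\{p\}$. But $\R s(x)=\R e_2$ at the points $x\neq p$ with $x_n=0$ for all $n\geq0$, and these accumulate at $p$. This is a contradiction. The case $L_p=\R e_2$ is the same with time reversed.

Finally, suppose that $A_{1/2}(x)C(x)=C(fx)A_2(x)$ for a continuous $C:X\to\GL_2(\R)$, and put $s'=Cs$. Then $A_{1/2}(x)s'(x)=2^{x_0}s'(fx)$. So $\det(s,s')$ is a continuous $f$-invariant function. It is therefore constant, and it vanishes at $p$. At the other fixed point, however, $s$ and $s'$ are eigenvectors of $A_{1/2}$ with the distinct eigenvalues $1/2$ and $2$. This contradiction completes the proof.
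\end{proof}

\noindent{\bf Remark:} By Theorem \ref{kalinin}, the exponential growth rate of $\sup_x\|A_t^n(x)\|\,\|A_t^n(x)^{-1}\|$ is $4=\nu^{-2\beta}$, with $\beta=1$. Fiber bunching asks for a rate below $\nu^{-\beta}$. Our argument does not decide what happens between these two values when there is no stable holonomy.

\section{A final remark on other groups}

One can ask Question 2 for cocycles with values in a group $G$, requiring $C$ to take its values in $G$ as well. For homomorphisms into $G$, this is the comparison between element-wise conjugacy and global conjugacy studied by Larsen \cite{larsen}. The classical argument for the orthogonal and symplectic groups carries over to cocycles.

\begin{cor}
Let $G$ be ${\rm O}_d(\C)$ or ${\rm Sp}_d(\C)$, and let $A,B:X\to G$ be $\beta$-H\"older cocycles over a hyperbolic system with the same periodic traces. If $A$ is fiber bunched and irreducible, then $A$ and $B$ are cohomologous by a H\"older map $X\to G$.
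\end{cor}

\begin{proof}
Let $C:X\to\GL_d(\C)$ be given by Theorem \ref{1}, and let $\dagger$ denote the adjoint for the bilinear form. Then $T=C^\dagger C$ is self-adjoint, and $T(fx)=A(x)T(x)A(x)^{-1}$. The characteristic polynomial of $T(x)$ is continuous and $f$-invariant. It is therefore constant on stable sets, and hence constant by (d). So there is one polynomial $g$ with $g(T(x))^2=T(x)$ for all $x$. The map $C\,g(T)^{-1}$ is again a H\"older conjugacy, and it takes its values in $G$.
\end{proof}

For other groups there is a further obstruction, already visible in the homomorphisms used by Blasius \cite{blasius}. Let $g,h\in\PGL_3(\C)$ be the images of $\diag(1,\omega,\omega^2)$, with $\omega$ a primitive cube root of unity, and of a cyclic permutation matrix. They generate a copy of $(\Z/3)^2$ whose non-trivial elements are all conjugate in $\PGL_3(\C)$. The pairs $(g,h)$ and $(g,h^{-1})$ are not conjugate, because their lifts to $\GL_3(\C)$ have different scalar commutators. Each pair defines a cocycle on $\{0,1\}^\Z$ depending only on $x_0$, and the two cocycles have conjugate periodic data. As they take values in a finite group, a continuous conjugacy would have the same value at any two points with the same future, and at any two points with the same past. It would then be constant, which is impossible.

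\end{document}
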